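\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem,parskip}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\D{\mathbb D}\def\E{\mathbb E}\def\T{\mathbb T}
\def\F{\mathcal F}\def\Hc{\mathcal H}\def\A{\mathcal A}
\def\Hb{\mathbf H}\def\I{\mathbf I}\def\J{\mathbf J}\def\U{\mathbf U}
\def\Db{\mathbf D}\def\Sb{\mathbf S}\def\Cb{\mathbf C}
\def\i{\mathrm i}\def\d{\mathrm d}\def\pa{\partial}\def\pb{\bar\partial}
\def\la{\langle}\def\ra{\rangle}\def\wt{\widetilde}

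\title{Segal amplitudes, higher-spin Ward identities, and integrability of the sine-Gordon and magnetic Ising field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sine-Gordon model and the critical Ising model in a magnetic field are the standard examples of massive quantum field theories that are believed to be integrable. We construct their conserved currents of higher spin at every value of the coupling constant, in finite and in infinite volume. For the sine-Gordon model in the whole attractive regime, we obtain infinitely many self-adjoint local charges that commute with each other and with the Hamiltonian on the circle. For generic parameters, these operators and charge conjugation have simple joint spectrum in the vacuum sector. For the Ising model, we obtain Zamolodchikov's charges of spins $7,11,13,17,19$. The proof carries the annulus amplitudes of Xiao and Xie over to potentials that break conformal invariance. Local fields are compatible families of states on shrinking circles, and we classify them.
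\end{abstract}

\tableofcontents

\section{Introduction}

The sine-Gordon model is the two-dimensional quantum field theory with formal path integral
\[
\la F\ra_\mu=\int F(\phi)\,e^{-S(\phi)}\,\mathrm D\phi,\qquad
S(\phi)=\frac1{4\pi}\int|\nabla\phi|^2\,\d^2z-\mu\int\cos\beta\phi\,\d^2z,
\]
where $\phi$ takes values in $\R/\frac{2\pi}\beta\Z$. We assume $0<\beta^2<2$. This is the attractive regime, which reads $0<\beta^2<4\pi$ in Coleman's normalization. The model is a perturbation $\la F\,e^{\mu\int\Phi}\ra$ of a Conformal Field Theory (CFT) by a primary field $\Phi=\cos\beta\phi$ of dimension $\Delta=\beta^2/2$. Our second example is the Ising CFT perturbed by its spin field $\Phi=\sigma$. There $\Delta=1/8$ and $\mu$ is the magnetic field. Both models have probabilistic constructions \cite{Fr,FP,CGN1,CGN2}.

Both are conjectured to be \textit{integrable}. This means that, besides the stress tensor, there are local currents
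\begin{equation}\label{eq_cons}
\pb\,T_{s+1}=\mu\,\pa\,\Theta_{s-1},\qquad s>1,
\end{equation}
whose charges commute with the Hamiltonian. From this hypothesis physicists deduce the absence of particle production \cite{Parke}, the sine-Gordon $S$-matrix \cite{ZZ}, and the $E_8$ mass spectrum of the Ising model \cite{Zam2}.

The evidence for \eqref{eq_cons} is perturbative. Lowenstein and Speer \cite{LS} found the sine-Gordon currents as formal power series. Zamolodchikov \cite{Zam1,Zam2} argued by counting dimensions that it suffices to check \eqref{eq_cons} to first order in $\mu$. His argument postulates that the perturbed theory has local fields in one-to-one correspondence with those of the CFT. The first-order condition is algebraic. For the sine-Gordon model it was studied in \cite{SY} and solved by Feigin and Frenkel \cite{FF}.

On the analytic side, convergence of the expansion in $\mu$ in finite volume goes back to \cite{Fr,CF}. The sine-Gordon stress tensor is constructed in \cite{FC}, and composite observables are studied in \cite{GP}. The higher currents are renormalized order by order in \cite{Zan}. At the endpoint $\beta^2=2$, Bauerschmidt and Webb \cite{BW} identified the model with free fermions, and they point out that the infinite-volume predictions of integrability are conjectural at other values. For the Ising model a mass gap is known \cite{CJN}. To our knowledge, \eqref{eq_cons} had not been established at nonzero coupling for any $\beta^2<2$, nor for the Ising model.

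In this paper we prove it. The method comes from the work of Xiao and Xie \cite{XX} on compactified imaginary Liouville theory \cite{GKR}. They treat annuli carrying a potential as bounded operators, and obtain the Virasoro Ward identities by cutting annuli out of a surface. Their potential has no sign. They control it by the Markov property, comparison with a small Dirichlet disk, and the Cotlar--Stein lemma. We apply these ideas to potentials that break conformal invariance. The operator of the annulus $r<|z|<2r$ then depends on $r$, through $\mu r^y$ with
\[
y:=2-\Delta>1.
\]
Following Segal's general prescription (see \cite{KS}), we view a local field as a family of states on small circles that is compatible with these operators. We solve the compatibility equation by a convergent series and classify the local fields. This proves Zamolodchikov's postulate, after which his counting applies.

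We now describe the results. Let $\F=\bigoplus\F_{h,\tilde h}$ be the space of fields of the CFT, graded by conformal weights, and let $\Hc$ be its completion. A field $T\in\F_{h,0}$ is called \textit{chiral}. It has operator products $T(z)A(w)\sim\sum_{k\ge0}(z-w)^{-k-1}(T_{(k)}A)(w)$, and we set
\begin{equation}\label{eq_R}
R(T):=\pi\sum_{k\ge0}\frac{(-1)^k}{k!}L_{-1}^k\,T_{(k)}\Phi .
\end{equation}
An \textit{integrable density of spin} $s\ge1$ is a field $T\in\F_{s+1,0}\setminus L_{-1}\F$ such that $T_{(0)}\Phi\in L_{-1}\F$. In that case $R(T)=L_{-1}\Theta$ for a unique $\Theta\in\F_{s-1+\Delta/2,\,\Delta/2}$.

\begin{thm}[\textbf{Ward identities}]\label{thm_ward}
Consider either model, or any perturbed CFT satisfying Assumption \ref{assmp}. Every $A\in\F$ has a deformation $[A]$, depending linearly on $A$. Amplitudes of disks and cylinders with insertions $[A_1](z_1)\cdots[A_k](z_k)$ at distinct points are bounded, smooth in the $z_j$, entire in $\mu$, and equal to those of the CFT at $\mu=0$. Inside them, the following identities hold for all $\mu\in\C$.
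\begin{enumerate}[label=\emph{(\arabic*)}]
\item For every chiral field $T$, we have $\pb[T]=\mu[R(T)]$.
\item If $T$ is an integrable density, then $\J_T:=[T]\,\d z+\mu[\Theta]\,\d\bar z$ is a closed $1$-form.
\item If moreover $A\in\F_{h,\tilde h}$ with $\tilde h<y/2$, for instance $A=\Phi$, then on a small circle around $w$,
\[\oint\J_T(z)\,[A](w)=2\pi\i\,[T_{(0)}A](w).\]
\end{enumerate}
\end{thm}

This is proved in Proposition \ref{prop_lift}, Corollary \ref{cor_class} and Proposition \ref{prop_ward}. For real $\mu$, the Hamiltonian on the unit circle and the momentum operator are
\begin{equation}\label{eq_H}
\Hb:=L_0+\wt L_0-\mu\int_0^{2\pi}\Phi(e^{\i x})\,\d x,\qquad \Sb:=L_0-\wt L_0 .
\end{equation}
The first is a form sum with compact resolvent (Proposition \ref{prop_FK}). By a \textit{conserved charge} we mean a self-adjoint operator that is the orthogonal sum of its restrictions to the eigenspaces of $\Hb$. Two conserved charges commute if these restrictions do.

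\begin{thm}[\textbf{Integrability of the sine-Gordon model}]\label{thm_SG}
Let $0<\beta^2<2$ and $\mu\in\R$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item For every odd $s\ge1$ there are conserved charges $\I_s,\wt\I_s$, given by integrating local currents of spins $s,-s$ over the circle. They all commute with each other and with $\Sb$. The $\I_s$ and the identity are linearly independent, and likewise for the $\wt\I_s$.
\item Let $\beta$ lie outside a countable set, and $\mu$ outside a countable set depending on $\beta$. In the sector of zero soliton number, the operators $\Hb,\Sb,(\I_s),(\wt\I_s)$ and the charge conjugation $\Cb:\phi\mapsto-\phi$ have simple joint spectrum.
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{Charges of the magnetic Ising model}]\label{thm_Ising}
For every $\mu\in\R$ and $s\in\{7,11,13,17,19\}$, the Ising Hamiltonian has conserved charges $\I_s,\wt\I_s$, given by integrating local currents of spins $s,-s$. The $\I_s$ and the identity are linearly independent. Each $\I_s$ commutes with $\Sb$ and with each $\wt\I_{s'}$.
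\end{thm}

These two theorems are proved in Section \ref{sec_charges}. The last one is proved in Section \ref{sec_inf}.

\begin{thm}[\textbf{Infinite volume}]\label{thm_inf}
In either model, let $\mu>0$ and switch on the interaction in a disk $\Lambda\subset\C$. As $\Lambda\uparrow\C$, all normalized correlation functions $\la[A_1](z_1)\cdots[A_k](z_k)\ra_\Lambda$ converge. The limits are smooth at distinct points and satisfy the identities of Theorem \ref{thm_ward}. For each integrable density $T$, the flux $\oint\J_T$ is nonzero in some limiting correlation function.
\end{thm}

\begin{remark}
We do not treat the repulsive regime $2<\beta^2<4$, and we do not construct particles or derive the $S$-matrix. For the Ising model, mutually commuting charges are expected for all $s$ coprime to $30$. By Proposition \ref{prop_charges}, this reduces to an algebraic statement about the Ising CFT, which we do not prove.
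\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec_back} fixes the framework and recalls the algebraic input. Section \ref{sec_amp} constructs the amplitudes and the Hamiltonian. Local fields are classified in Section \ref{sec_fields}, and the Ward identities follow in Section \ref{sec_ward}. Section \ref{sec_charges} treats the charges, and Section \ref{sec_inf} the infinite volume limit. Appendix \ref{app} proves the basic estimate for the two models.

\section{Background and notations}\label{sec_back}

We write $\D$ for the closed unit disk, $\D^\circ$ for its interior and $\T$ for its boundary. A \textit{parametrized disk} is an injective holomorphic map $f$ defined near $\D$, with $f(\D)\subset\D^\circ$. Scalar products $(\cdot,\cdot)$ are linear in the second variable.

\subsection{Unitary conformal field theories}

The space $\F$ carries two commuting unitary representations $L_n,\wt L_n$ of the Virasoro algebra. It is the direct sum of the joint eigenspaces $\F_{h,\tilde h}$ of $L_0,\wt L_0$. These vanish unless $h,\tilde h\ge0$ and $h-\tilde h\in\Z$, and $\F_{0,0}$ is spanned by a unit vector $\Omega$. The operator $\Db:=L_0+\wt L_0$ has compact resolvent on $\Hc$. Note that $\Db\ge|\Sb|$, and that $L_{-1}$ is injective on $\F_{h,\tilde h}$ if $h\ne0$.

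A product $X=\prod_jA_j(z_j)$ of fields at distinct points of $\D^\circ$ defines a vector $|X\ra\in\Hc$. It is multilinear, symmetric, weakly real-analytic, and unchanged by inserting $\Omega$. A conformal map $f$ acts on such products by the usual change of coordinates $f_*$. For $f(\zeta)=z_0+r\zeta$ with $r>0$, it replaces $A(z)$ by $(r^{\Db}A)(f(z))$. We use the following standard properties.
\begin{enumerate}[label=(C\arabic*)]
\item We have $|A(z)\ra=e^{zL_{-1}+\bar z\wt L_{-1}}A$. Rotations are implemented by $e^{\i\vartheta\Sb}$, and the correlation functions $(\Omega,|X\ra)$ are M\"obius invariant.
\item If $f$ is a parametrized disk and $Y$ is a product of fields outside $f(\D)$, then
$|Y\,f_*X\ra=\sum_e(e,|X\ra)\,|Y\,f_*e(0)\ra$ weakly. Here $e$ runs over a homogeneous orthonormal basis of $\F$.
\item The chiral fields form a vertex operator algebra with conformal vector $\nu=L_{-2}\Omega$ and nondegenerate two-point function. For $T$ chiral and $e,A\in\F$, the function $(e,|T(z)A(w)\ra)$ is a polynomial in $z,w,\bar w,(z-w)^{-1}$. Its polar part is $\sum_{k\ge0}(z-w)^{-k-1}(e,|(T_{(k)}A)(w)\ra)$. The mirror statements hold for antichiral fields.
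\item There is an antiunitary involution $\theta$ of $\F$, commuting with $L_n,\wt L_n$, with $\theta|\prod A_j(z_j)\ra=|\prod(\theta A_j)(\bar z_j)\ra$. Let $E(w)=e^{\i w}$ and $0<\operatorname{Im}w_j<\tau$. The adjoint of
\[A\mapsto\Big|E_*\Big(\prod A_j(w_j)\Big)\,(e^{-\tau\Db}A)(0)\Big\ra\]
is obtained by replacing each $A_j(w_j)$ with $(\theta A_j)(\bar w_j+\i\tau)$.
\end{enumerate}

\begin{assumption}\label{assmp}
The field $\Phi=\theta\Phi\in\F_{\Delta/2,\Delta/2}$ is primary, with $0<\Delta<1$. Let $f_1,\dots,f_k$ be parametrized disks with disjoint images, and $\Sigma:=\D^\circ\setminus\bigcup_if_i(\D)$. For distinct $z_1,\dots,z_n\in\Sigma$, let $d_j$ be the distance from $z_j$ to $\pa\Sigma\cup\{z_l:l\ne j\}$. Then the operator
\begin{equation}\label{eq_K}
K:A_1\otimes\dots\otimes A_k\mapsto\Big|\prod_if_{i*}A_i(0)\prod_j\Phi(z_j)\Big\ra
\quad\text{satisfies}\quad
\|K\|_{\Hc^{\otimes k}\to\Hc}\le C^{n+1}\prod_jd_j^{-\Delta},
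\end{equation}
where $C$ depends only on the $f_i$. If $k=1$ and $f_1$ is affine, then $C$ does not depend on $f_1$.
\end{assumption}

\subsection{The two models}

The CFT underlying the sine-Gordon model is the compactified boson
\[
\F=\bigoplus_{m,k\in\Z}F_{m\beta+k/\beta}\otimes\overline{F_{m\beta-k/\beta}} .
\]
Here $F_p$ is the Heisenberg Fock module of lowest weight $p^2/4$, and $k$ is the soliton number. The Ising CFT is $\F=\bigoplus_{h\in\{0,1/16,1/2\}}M^h\otimes\overline{M^h}$, where $M^h$ is the irreducible Virasoro module with $c=1/2$ and lowest weight $h$. For these theories and properties (C1)--(C4), see \cite{DMS,KO,HK,AMT}. Both satisfy Assumption \ref{assmp}, by Proposition \ref{prop_onsager}.

We say that two integrable densities \textit{commute} if $T_{(0)}T'\in L_{-1}\F$. For the boson, put $u=\i\beta\,\pa\phi$. We use the following result.

\begin{thm}[Feigin--Frenkel {\cite[Section 4]{FF}}]\label{thm_FF}
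Let $s$ be odd and $\beta^2$ generic. Modulo total derivatives, the polynomials $T$ in $u,\pa u,\dots$ of weight $s+1$ with $T_{(0)}e^{\pm\i\beta\phi}\in L_{-1}\F$ form a line. These densities commute. They are deformations in $\beta^2$ of the conserved densities of the modified KdV equation.
\end{thm}

The classical densities are even in $u$, and their quadratic part is a nonzero multiple of $(\pa^{(s-1)/2}u)^2$ modulo derivatives. Fix a complement of the total derivatives spanned by monomials. The condition on $T$ is then a linear system over $\mathbb Q[\beta^2]$. Let $T_{s+1}$ be a solution with coprime entries. It is nonzero for every $\beta$, and polynomial identities extend from generic $\beta$ to all $\beta$. So the $T_{s+1}$ are commuting integrable densities for every $\beta\neq0$. By generic uniqueness and the classical limit, they are even in $u$. Since $\theta u=\Cb u=-u$, they are fixed by $\theta$ and $\Cb$.

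For the Ising model we use Zamolodchikov's count \cite{Zam1,Zam2}. Write $M^h_l$ for the subspace of level $l$. The map $T\mapsto T_{(0)}\sigma$ induces a linear map $M^0_{s+1}/L_{-1}M^0_s\to M^{1/16}_s/L_{-1}M^{1/16}_{s-1}$, defined over $\R$. The dimension of $M^0_l$ is the number of partitions of $2l$ into distinct odd parts. That of $M^{1/16}_l$ is the number of partitions of $l$ into distinct parts. This gives
\[
\begin{array}{c|ccccc}
s&7&11&13&17&19\\\hline
\text{dimension of the source}&2&3&4&7&9\\
\text{dimension of the target}&1&2&3&6&8
\end{array}
\]
Hence each of these spins has an integrable density fixed by $\theta$. In both models, exchanging the chiralities gives antichiral densities $\wt T_{s+1}$, to which we assign spin $-s$.

\section{Amplitudes and the Feynman--Kac formula}\label{sec_amp}

The next lemma is the nearest-neighbor estimate of Gunson and Panta \cite{GuPa} (see also \cite{JSW}), with a boundary added.

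\begin{lem}\label{lem_nn}
For $0<\delta<1$ we have $\int_{\Sigma^n}\prod_jd_j^{-\delta}\,\d^2z_j\le C^nn^{n\delta/2}$. The constant depends only on $\delta$ and on a bound for $\int_\Sigma\operatorname{dist}(z,\pa\Sigma)^{-\delta}\,\d^2z$.
\end{lem}
\begin{proof}
The open disks of radius $d_j/2$ around the $z_j$ are disjoint, so $\sum d_j^2\le4$. We may thus insert the factor $e^{4n}\prod_je^{-nd_j^2}\geq1$. Draw an arrow from each $z_j$ to the point, or to the boundary, that realizes $d_j$. For almost every configuration, all cycles have length two.

Fix a diagram with $a$ such cycles and $b$ other points whose arrow ends at a point. Integrate starting from the leaves. Each of the $b$ points contributes at most $Cn^{\delta/2-1}$, each cycle at most $Cn^{\delta-1}$, and each point attached to the boundary at most $C$. There are at most $3^nn^{a+b}$ such diagrams, and $2a+b\le n$. Summing over $a,b$ gives the bound.
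\end{proof}

For $g\in L^\infty(\Sigma)$, we define the \textit{amplitude}
\begin{equation}\label{eq_amp}
\A^g_{f_1,\dots,f_k}:=\sum_{n\ge0}\frac1{n!}\int_{\Sigma^n}K(z_1,\dots,z_n)\prod_jg(z_j)\,\d^2z_j .
\end{equation}
We write $f^*g:=|f'|^y\,g\circ f$.

\begin{prop}\label{prop_amp}
The amplitude is a bounded operator $\Hc^{\otimes k}\to\Hc$, entire in $g$. It satisfies the gluing rule
\[
\A^g_{f_1,\dots,f_k}\circ\big(\A^{f_1^*g}_{h_1,\dots,h_l}\otimes\mathrm{id}\big)=\A^g_{f_1\circ h_1,\dots,f_1\circ h_l,f_2,\dots,f_k}.
\]
For constant $g$ and a single round hole, it is locally bounded and weakly continuous in the center of the hole.
\end{prop}
\begin{proof}
The series converges absolutely by \eqref{eq_K} and Lemma \ref{lem_nn}. To glue, sort the integration points on the right according to whether they lie in $f_1(\D)$. Then use (C2) and $f_*\Phi(z)=|f'(z)|^\Delta\Phi(f(z))$.

When a round hole moves, matrix elements of the integrand between vectors of $\F$ converge almost everywhere. They are bounded in $L^p$ for $1<p<1/\Delta$, by Lemma \ref{lem_nn} with $\delta=p\Delta$. So each term is continuous, and the series converges uniformly.
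\end{proof}

The cylinder $\{w\in\C/2\pi\Z:0<\operatorname{Im}w<\tau\}$ with coupling $\mu$ corresponds under $E$ to $f_1=e^{-\tau}\mathrm{id}$ and $g=\mu|z|^{-y}$. The following proof adapts \cite[Proposition A.1]{XX}.

\begin{prop}[\textbf{Feynman--Kac formula}]\label{prop_FK}
The form $V=\int_0^{2\pi}\Phi(e^{\i x})\,\d x$ on $\F$ is bounded relative to the form of $\Db$, with relative bound zero. For real $\mu$, the form sum $\Hb=\Db-\mu V$ is self-adjoint with compact resolvent. The amplitude of the cylinder of height $\tau$ is $e^{-\tau\Hb}$.
\end{prop}
\begin{proof}
For $0<s,t\le1$, put $G(x)=e^{-s\Db}\Phi(e^{\i x})e^{-t\Db}$. By (C2) and (C4), $G(x')^*G(x)$ is the operator of a cylinder with two insertions, each at distance at least $t$ from the boundary. The uniform case of \eqref{eq_K} gives
\[
\|G(x')^*G(x)\|^{1/2}\le C\min(t,|e^{\i x}-e^{\i x'}|)^{-\Delta}.
\]
The same holds for $G(x')G(x)^*$ with $s$ in place of $t$. Since $\Delta<1$, the integrals of these bounds over $x$ are at most $Ct^{-\Delta}$ and $Cs^{-\Delta}$. The continuous Cotlar--Stein lemma \cite{CV} bounds $\|\int G\|$ by their geometric mean:
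\[
\|e^{-s\Db}Ve^{-t\Db}\|\le C(st)^{-\Delta/2}.
\]
Take $\Delta/2<a<1/2$ and write $(\Db+1)^{-a}=\Gamma(a)^{-1}\int_0^\infty t^{a-1}e^{-t}e^{-t\Db}\,\d t$. It follows that $(\Db+1)^{-a}V(\Db+1)^{-a}$ is bounded. This proves the first two claims.

Since $2a<1$, the Dyson series of $e^{-\tau\Hb}$ converges in norm. Its coefficient of $\mu^n$ is
\[
\int_{0<t_1<\dots<t_n<\tau}e^{-t_1\Db}Ve^{-(t_2-t_1)\Db}\cdots Ve^{-(\tau-t_n)\Db}\,\d t .
\]
Cutting the cylinder between consecutive insertions identifies this with the coefficient in \eqref{eq_amp}.
\end{proof}

\section{Local fields}\label{sec_fields}

For a closed round disk $B=B(z_0,r)\subset\C$, put $f_B(\zeta)=z_0+r\zeta$. For disjoint round disks $B_1,\dots,B_k\subset B^\circ$, set
\[
\U_{B;B_1,\dots,B_k}:=\A^{\mu r^y}_{f_B^{-1}\circ f_{B_1},\dots,f_B^{-1}\circ f_{B_k}},\qquad \U(r,r'):=\U_{B(0,r);B(0,r')}.
\]
A superscript $(n)$ denotes the coefficient of $\mu^n$. The operators $\U$ are invariant under translations and covariant under rotations. A dilation by $\lambda$ multiplies $\U^{(n)}$ by $\lambda^{ny}$. In particular
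\begin{equation}\label{eq_step}
\U(2r,r)=2^{-\Db}+\sum_{l\ge1}(\mu r^y)^l\,U_l,
\end{equation}
where the series is entire and the $U_l$ commute with $\Sb$ and $\theta$.

\begin{defn}\label{def_field}
A \textit{local field of weights} $(h,\tilde h)$ assigns to each round disk $B$ an $\Hc$-valued distribution $v_B$ on $B^\circ$, entire in $\mu$, such that:
\begin{enumerate}[label=(\roman*)]
\item $v_B=\U_{B;B'}\,v_{B'}$ in the interior of $B'$, whenever $B'\subset B^\circ$;
\item $v_{B+a}(z+a)=v_B(z)$ for $a\in\C$;
\item $v_{B(0,r)}(e^{\i\vartheta}z)=e^{\i\vartheta(\Sb-h+\tilde h)}\,v_{B(0,r)}(z)$;
\item for each $n$, the distribution $2^{j(h+\tilde h-ny)}\,v^{(n)}_{B(0,2^j)}(2^j\,\cdot)$ is a polynomial in $j\in\Z$.
\end{enumerate}
\end{defn}

The polynomials in (iv) allow for logarithmic corrections to scaling. If $v$ is a local field, then so are $\pa v$, $\pb v$ and $\mu v$. Their weights are shifted by $(1,0)$, $(0,1)$ and $(y/2,y/2)$ respectively. Write $P(z):=e^{zL_{-1}+\bar z\wt L_{-1}}$. By (C1), the field $A$ of the unperturbed CFT is given on $B=B(z_0,r)$ by
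\begin{equation}\label{eq_free}
z\mapsto r^{-\Db}P(z-z_0)A .
\end{equation}

\begin{lem}\label{lem_lead}
Let $v$ be a local field of weights $(h,\tilde h)$ with $v^{(l)}=0$ for $l<n$. Then $v^{(n)}$ has the form \eqref{eq_free} for some $A\in\F_{h-ny/2,\,\tilde h-ny/2}$.
\end{lem}
\begin{proof}
We work in the direct product $\widehat\F$ of the eigenspaces of $\Db$, where $r^\Db$ and $P(z)$ are invertible. For $B=B(z_0,r)$ and $B'=B(z_0',r')$, condition (i) at order $n$ reads
\[
v_B^{(n)}=r^{-\Db}P(z_0'-z_0)\,r'^{\,\Db}\,v^{(n)}_{B'} .
\]
So $P(z_0-z)\,r^\Db v_B^{(n)}(z)$ does not depend on $B$, and defines an $\widehat\F$-valued distribution on $\C$. By (ii) it is a constant $A$. This proves \eqref{eq_free}, with $A\in\widehat\F$.

Let $A_d$ be the component of $A$ on which $\Db=d$. By (iv), $2^{j(h+\tilde h-ny-d)}A_d$ is a polynomial in $j$. Hence $A_d=0$ unless $d=h+\tilde h-ny$. Finally, (iii) gives $\Sb A=(h-\tilde h)A$.
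\end{proof}

We now show that every leading term occurs.

\begin{prop}\label{prop_lift}
For each $A\in\F_{h,\tilde h}$ there is a local field $[A]$ of weights $(h,\tilde h)$ that equals \eqref{eq_free} at $\mu=0$. It is locally bounded and weakly continuous in $z$, and linear in $A$.
\end{prop}
\begin{proof}
Put $a=h+\tilde h$. We work in the subspace $\{\Sb=h-\tilde h\}$ of $\Hc$. We look for a solution of $\Psi_A(2r)=\U(2r,r)\Psi_A(r)$ on dyadic radii, of the form
\begin{equation}\label{eq_Psi}
\Psi_A(2^j)=\sum_{n\ge0}\mu^n\,2^{j(ny-a)}\,p_n(j),\qquad p_0=A,
\end{equation}
where the $p_n$ are $\Hc$-valued polynomials. By \eqref{eq_step}, the equation is
\begin{equation}\label{eq_rec}
2^{ny-a}\,p_n(j+1)-2^{-\Db}p_n(j)=\sum_{l=1}^nU_l\,p_{n-l}(j).
\end{equation}
Since $2^{-\Db}$ is compact, $2^{ny-a}-2^{-\Db}$ has a bounded inverse on the orthogonal complement of $\ker(\Db-a+ny)$. There \eqref{eq_rec} has a unique polynomial solution, of the same degree as the right side. On the kernel we solve by summation, and normalize the solution to vanish at $j=0$. This raises the degree by one.

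The kernel is trivial for $n>a/y$, so the degrees stay bounded. On polynomials of this bounded degree, for large $n$, the left side of \eqref{eq_rec} has an inverse of norm at most $C2^{-ny}$. Given $M>0$, we have $C2^{-ny}\sum_l\|U_l\|M^l\le1$ for large $n$. Induction gives $\|p_n\|\le C_MM^{-n}$. So \eqref{eq_Psi} is entire in $\mu$.

For small dyadic $\rho$, define
\begin{equation}\label{eq_lift}
[A]_B(z):=\U_{B;B(z,\rho)}\,\Psi_A(\rho).
\end{equation}
By gluing, this does not depend on $\rho$ and satisfies (i). Properties (ii)--(iv) follow from the covariance of $\U$ and from \eqref{eq_Psi}. The regularity in $z$ comes from Proposition \ref{prop_amp}.
\end{proof}

\begin{remark}\label{rmk_res}
By construction, $\Psi_{\theta A}=\theta\Psi_A$ for real $\mu$. If $\min(h,\tilde h)<y/2$, then $a-ny<|h-\tilde h|$ for all $n\ge1$. Since $\Db\ge|\Sb|$, no kernel occurs in \eqref{eq_rec} and the $p_n$ are constants. This applies to chiral fields, to $\Phi$ and to $\Theta$.
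\end{remark}

\begin{cor}[\textbf{Classification of local fields}]\label{cor_class}
Every local field of weights $(h,\tilde h)$ can be written uniquely as a finite sum $\sum_n\mu^n[A_n]$ with $A_n\in\F_{h-ny/2,\,\tilde h-ny/2}$. Every local field is smooth in $z$.
\end{cor}
\begin{proof}
Apply Lemma \ref{lem_lead}, subtract $\mu^n[A_n]$, and repeat. Once $ny/2>\min(h,\tilde h)$, the lemma shows that all remaining Taylor coefficients vanish. The remainder is entire in $\mu$, hence zero. All derivatives of a local field are again local fields, so they are locally bounded and weakly continuous. This gives smoothness.
\end{proof}

For example, $[\Omega]_B$ is the amplitude of $B$ with no hole. Its derivative with respect to the coupling function is a local field with leading term $\Phi$. This field equals $[\Phi]$, because $\Delta<y$. So $[\Phi]$ is the usual field $\cos\beta\phi$ or $\sigma$ of the interacting model.

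To \textit{insert} local fields $v_1(z_1),\dots,v_k(z_k)$ in a disk, choose small disjoint round disks $B_i$ with $z_i\in B_i^\circ$. Then apply $\U_{B;B_1,\dots,B_k}$ to $\bigotimes_i(v_i)_{B_i}(z_i)$. On the cylinder we use the holes $E\circ f_{B_i}$ instead. They pull $\mu|z|^{-y}$ back to $\mu r_i^y$, where $r_i$ is the radius of $B_i$. By gluing and (i), the result does not depend on the $B_i$. Locally in the $z_i$, it is a fixed bounded operator applied to the fields. Therefore it is smooth, and every identity between local fields holds inside it.

\section{Ward identities}\label{sec_ward}

\begin{prop}[\textbf{Ward identities}]\label{prop_ward}
Statements \emph{(1)--(3)} of Theorem \ref{thm_ward} hold.
\end{prop}
\begin{proof}
(1) Let $T\in\F_{h,0}$. The local field $\pb[T]$ has weights $(h,1)$ and vanishes at $\mu=0$. For $n\ge2$ we have $1-ny/2<0$. By Corollary \ref{cor_class}, $\pb[T]=\mu[A_1]$ for a single $A_1\in\F$. It remains to compute $A_1$.

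Take $B=\D$ in \eqref{eq_lift} and extract the coefficient of $\mu$:
\[
[T]^{(1)}_\D(z)=\int_{\D\setminus B(z,\rho)}|T(z)\Phi(w)\ra\,\d^2w+\U^{(0)}_{\D;B(z,\rho_0)}\,(\rho/\rho_0)^{\Db}\rho^{y-h}p_1 ,
\]
where $\rho_0$ is small and fixed. On the spin sector of $p_1$ we have $\Db\ge h$, so the last term is $O(\rho^y)$. Thus $[T]^{(1)}_\D$ is the circular principal value of the integral. We pair it with $e\in\F$ and use (C3). The regular part is holomorphic in $z$. For the polar part we use
\[
\mathrm{p.v.}\,z^{-k-1}=\frac{(-1)^k}{k!}\,\pa^k\frac1z,\qquad \pb\,\frac1z=\pi\delta_0 .
\]
This gives
\[
\pb\,(e,[T]^{(1)}_\D(z))=\pi\sum_k\frac{(-1)^k}{k!}\,\pa^k\big(e,|(T_{(k)}\Phi)(z)\ra\big)=\big(e,|R(T)(z)\ra\big).
\]
So $A_1=R(T)$.

(2) The local field $\pa[\Theta]-[L_{-1}\Theta]$ vanishes at $\mu=0$. Its second weight is $\Delta/2<y/2$, so it is zero by Corollary \ref{cor_class}. With (1), we obtain $\pb[T]=\mu\,\pa[\Theta]$, which says that $\d\J_T=0$.

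(3) Let $T$ have spin $s$. For a local field $v$, define $(\delta_Tv)_B(w)$ by inserting $\oint\J_T(z)\,v(w)$ in $B$. By (2) it does not depend on the circle around $w$. Consequently $\delta_T$ commutes with $\pa$ and $\pb$. Gluing and the covariance of $\U$ show that $\delta_Tv$ is a local field, with weights shifted by $(s,0)$. By (C3), $\delta_T[A]-2\pi\i[T_{(0)}A]$ vanishes at $\mu=0$. If $\tilde h<y/2$, it is zero by Corollary \ref{cor_class}.
\end{proof}

In the same way, an antichiral density $\wt T$ gives a closed form $\J_{\wt T}=[\wt T]\,\d\bar z+\mu[\wt\Theta]\,\d z$. The next lemma is the local form of the commutativity of charges.

\begin{lem}\label{lem_exact}
Let $T$ be an integrable density of spin $s$. Let $T'$ be either
\begin{enumerate}[label=\emph{(\alph*)}]
\item an integrable density of spin $s'$ commuting with $T$, or
\item an antichiral integrable density of spin $-s'$, where $2s/y\notin\N$ and $2s'/y\notin\N$.
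\end{enumerate}
Then $\delta_T\J_{T'}=\d\chi$ for a local field $\chi$.
\end{lem}
\begin{proof}
We begin with a fact about the CFT. Let $A\in\F_{h+1,\tilde h}$ and $A'\in\F_{h,\tilde h+1}$ satisfy $\wt L_{-1}A=L_{-1}A'$, where $h\tilde h\ne0$. We claim that
\begin{equation}\label{eq_poincare}
A=L_{-1}G,\qquad A'=\wt L_{-1}G\qquad\text{for some }G\in\F_{h,\tilde h}.
\end{equation}
If $h<0$, then $A'=0$, and $A=0$ by injectivity of $\wt L_{-1}$. The case $\tilde h<0$ is symmetric. Suppose $h,\tilde h>0$. By unitarity, the fields with both weights positive form a free module over $\C[L_{-1},\wt L_{-1}]$, generated by quasi-primary fields. In a free module, \eqref{eq_poincare} follows by divisibility.

Now $\alpha=\delta_T\J_{T'}$ is a closed $1$-form whose components are local fields. Suppose that, after subtracting an exact form, it is $O(\mu^n)$. By Lemma \ref{lem_lead}, its coefficient of $\mu^n$ is $A\,\d z+A'\,\d\bar z$ with $\wt L_{-1}A=L_{-1}A'$. The weights are as above, with
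\[
(h,\tilde h)=\big(s+s'-\tfrac{ny}2,\,-\tfrac{ny}2\big)\ \text{ in case (a)},\qquad
(h,\tilde h)=\big(s-\tfrac{ny}2,\,s'-\tfrac{ny}2\big)\ \text{ in case (b)}.
\]
In case (b) we always have $h\tilde h\ne0$. In case (a) there are two exceptions. If $n=0$, then $A'=0$ and $A=2\pi\i\,T_{(0)}T'$, so \eqref{eq_poincare} holds with a chiral $G$ by hypothesis. If $h=0$, then $\tilde h\le-2$, so $A=A'=0$.

Thus \eqref{eq_poincare} always holds, and subtracting $\mu^n\,\d[G]$ leaves $O(\mu^{n+1})$. For large $n$ the weights are negative and nothing needs to be subtracted. The remainder is then an entire function of $\mu$ with vanishing Taylor series.
\end{proof}

The last lemma will show that the currents remain nontrivial at every coupling.

\begin{lem}\label{lem_short}
Let $T_1,\dots,T_l$ be integrable densities of distinct spins, let $c\in\C^l\setminus\{0\}$, and put $v=\sum_ic_i\,\delta_{T_i}[\nu]$. There are a chiral field $A'$, an integer $b$ and a constant $c'\ne0$ such that, inside any amplitude,
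\[
r^b\,[A'](w+\i r/2)\,v(w)\longrightarrow c'\,[\Omega](w)\qquad\text{as }r=2^j\to0 .
\]
\end{lem}
\begin{proof}
For $T$ of spin $s$, skew-symmetry gives $T_{(0)}\nu\in L_{-1}(sT+L_{-1}\F)$. This field is nonzero because $T\notin L_{-1}\F$. By Theorem \ref{thm_ward}(3), $v$ is therefore a nonzero sum of fields $[A_d]$ with $A_d\in\F_{d,0}$. Let $A$ be the nonzero term of largest weight $d$. By (C3), there is a chiral $A'$, of some weight $d'$, such that $\psi:=|A'(\i/2)A(0)\ra$ has $c':=(\Omega,\psi)\ne0$. Put $b=d+d'$.

Let $\psi_r$ be the amplitude of $B(w,r)$ with the insertion in the statement. By \eqref{eq_Psi} and Remark \ref{rmk_res}, $\psi_r\to\psi$. Fix a small dyadic $r_0$. By \eqref{eq_step}, the norms $\|\U(r_0,r)\|$ are bounded by a convergent product. For fixed $m$,
\[
\U(2^mr,r)\psi_r-c'\,\Psi_\Omega(2^mr)\longrightarrow2^{-m\Db}\psi-c'\,\Omega\qquad(r\to0),
\]
and the right side tends to $0$ as $m\to\infty$. Hence $\U(r_0,r)\psi_r\to c'\,\Psi_\Omega(r_0)$.
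\end{proof}

\section{Conserved charges}\label{sec_charges}

In this section $\mu$ is real and all densities are fixed by $\theta$. By \eqref{eq_R} and uniqueness, so is $\Theta$.

Let $\mathbf K_T(\tau)$ be the amplitude of the cylinder of height $\tau$, with $\J_T$ integrated along a horizontal circle. Since $\J_T$ is closed, the height of that circle does not matter. Gluing a cylinder at either end therefore gives
\begin{equation}\label{eq_comm}
\mathbf K_T(\tau+\tau')=e^{-\tau'\Hb}\,\mathbf K_T(\tau)=\mathbf K_T(\tau)\,e^{-\tau'\Hb}.
\end{equation}
By (C4) and Remark \ref{rmk_res}, $\mathbf K_T(\tau)$ is self-adjoint. By \eqref{eq_comm}, it preserves each eigenspace of $\Hb$, and
\[
\I_T:=e^{\tau\Hb}\,\mathbf K_T(\tau)
\]
does not depend on $\tau$. So $\I_T$ is a conserved charge. It commutes with $\Sb$ by rotation invariance. The same construction applies to antichiral densities.

\begin{prop}\label{prop_charges}
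If $T,T'$ are as in Lemma \ref{lem_exact}, then $\I_T$ and $\I_{T'}$ commute. If $T_1,\dots,T_l$ are integrable densities of distinct spins, then $\I_{T_1},\dots,\I_{T_l}$ and the identity are linearly independent.
\end{prop}
\begin{proof}
Integrate $\J_T(z)$ and $\J_{T'}(w)$ along two horizontal circles. Depending on their order, the amplitude is $e^{-\tau\Hb}\I_T\I_{T'}$ or $e^{-\tau\Hb}\I_{T'}\I_T$. For fixed $w$, the difference of the two $z$-circles is homologous to a small circle around $w$. So, up to sign, $e^{-\tau\Hb}[\I_T,\I_{T'}]$ is the amplitude with $\delta_T\J_{T'}=\d\chi$ integrated along a closed curve. This is zero.

Suppose that $\sum c_i\I_{T_i}$ is a scalar, with $c\neq0$. Then moving its contour across an insertion $[\nu](w)$ does not change a cylinder amplitude. So the field $v$ of Lemma \ref{lem_short} vanishes in every cylinder amplitude whose other insertions lie at different heights. That lemma then gives $c'e^{-\tau\Hb}=0$, a contradiction.
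\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Ising}]
Use the densities of Section \ref{sec_back}. Here $2s/y=16s/15$, which is not an integer for any of the five spins. So Proposition \ref{prop_charges} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_SG}]
(1) Let $\I_s$ and $\wt\I_s$ be the charges of $T_{s+1}$ and $\wt T_{s+1}$. Proposition \ref{prop_charges} and its mirror image give every claim, except $[\I_s,\wt\I_{s'}]=0$ for rational $\beta^2$. We obtain this by continuity.

Identify the spaces $\Hc$ for different $\beta$ through the labels $(m,k)$ and the oscillator bases. By Proposition \ref{prop_onsager} and dominated convergence, amplitudes with fixed holes are norm continuous in $\beta$. Their bounds are locally uniform in $\beta$. By Remark \ref{rmk_res}, the recursion \eqref{eq_rec} for $T_{s+1}$, $\Theta$ and their mirror images meets no kernel. So their states $\Psi$ are continuous in $\beta$. It follows that $e^{-\tau\Hb}[\I_s,\wt\I_{s'}]$ is continuous in $\beta$. It vanishes for irrational $\beta^2$, hence always.

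(2) All our operators preserve the soliton number. They commute with $\Cb$, which fixes $\Phi$ and the densities. We restrict to soliton number zero.

First let $\mu=0$. On the subspace of level $N$ in $F_{m\beta}$, the matrices $\beta^{-2}\I_s$ are polynomials in $\beta$. At $\beta=0$ only the quadratic part of the classical density survives. Up to an additive constant and a nonzero factor, the matrix is then $\sum_{l\ge1}l^sN_l$, where $N_l$ is the occupation number of mode $l$. Odd power sums distinguish partitions. So some fixed linear combination of these matrices has simple spectrum at $\beta=0$, and hence for all but finitely many $\beta$.

Discard these values of $\beta$ for all $m,N$ and both chiralities. Discard also those with $\beta^2$ rational. Then the eigenvalues of $\Db$ and $\Sb$ determine $|m|$ and both levels. The charges determine a vector in the sector $m$, and $\Cb$ resolves the remaining degeneracy between $m$ and $-m$. So the joint spectrum is simple at $\mu=0$.

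By Proposition \ref{prop_FK}, $\Hb(\mu)$ is a self-adjoint analytic family of type (B) with compact resolvent. By \cite[Chapter VII, Theorem 3.9 and Remark 4.22]{Kato}, we can write $\Hb(\mu)=\sum_jE_j(\mu)\Pi_j(\mu)$ for all real $\mu$. Here the $\Pi_j$ are real-analytic orthogonal projections of finite rank summing to the identity, and the $E_j$ are distinct real-analytic functions. Outside a countable set of $\mu$, the numbers $E_j(\mu)$ are distinct. There all our operators commute with $\Pi_j(\mu)$. Since $\mathbf K_T(\tau)$ is entire in $\mu$, they do so for every $\mu$, and their restrictions to the range of $\Pi_j$ are analytic.

For each $j$, some linear combination of these restrictions has simple spectrum at $\mu=0$. Its discriminant is analytic and not identically zero. Removing its zeros, for all $j$, proves the claim.
\end{proof}

\section{The infinite volume limit}\label{sec_inf}

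For a bounded function $g\ge0$ of compact support, write $\Phi(g)=\int g\,\Phi$ and $Z(g)=\la e^{\Phi(g)}\ra$. Let $\la\cdot\ra_g$ be the normalized expectation with weight $e^{\Phi(g)}$.

In both models these are probabilistic objects. For the boson, $\la\cdot\ra$ is the law of the whole-plane Gaussian Free Field (GFF) with a uniform zero mode modulo $2\pi/\beta$, and $\Phi$ is the real part of its imaginary chaos \cite{Fr,JSW}. For the Ising model, $Z(g)$ is the limit of the corresponding expectations in the critical lattice model \cite{CHI,CGN1,CGN2}.

\begin{lem}\label{lem_mix}
Fix $r,M>0$. There is a constant $C$ such that the following hold.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item Let $W=\{r/8\le|z|\le8r\}$ or $W=\{|z|\le8r\}$. If $g\le M$ on $W$, then $C^{-1}\le Z(g)/Z(g\mathbf 1_{W^c})\le C$.
\item If $g_1$ is supported in $\{|z|\le r/8\}$ and $g_2$ in $\{|z|\ge8r\}$, then $Z(g_1+g_2)\le CZ(g_1)Z(g_2)$.
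\end{enumerate}
\end{lem}
\begin{proof}
(1) It suffices to bound the conditional expectation of $e^{\Phi(g\mathbf 1_W)}$, given the field outside $W$, from both sides. The conditional mean of $\Phi(z)$ is $O(\operatorname{dist}(z,\pa W)^{-\Delta})$ in both models. So Jensen's inequality gives the lower bound.

For the boson, the upper bound follows by expanding the exponential and using \eqref{eq_kappa} and Lemma \ref{lem_nn}. For the lattice Ising model, plus boundary conditions give the largest value. The GHS inequality bounds its logarithm by the mean plus half the variance. Both are bounded uniformly in the mesh, as in \cite{CGN1}.

(2) Apply a M\"obius map with pole on $\{|z|=r\}$. The sets $\{|z|\le r/4\}$ and $\{|z|\ge4r\}$ become disjoint bounded disks $B_1,B_2$. Each $g_i$ is now supported in a fixed smaller disk inside $B_i$. Let $Z_i$ be the expectation of $e^{\Phi(g_i)}$ in $B_i$, with zero boundary values for the boson and plus boundary conditions for the lattice Ising model. We claim that
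\[
Z(g_1+g_2)\le Z_1Z_2,\qquad Z(g_i)\ge cZ_i .
\]
For the boson, condition on the field outside the disks, and let $\eta$ be its harmonic extension. In the expansion of the exponential, $\eta$ only multiplies positive terms by phases. This gives the first inequality. For the second, choose $\chi\in C_c^\infty(B_i^\circ)$ equal to $1$ on the smaller disk. The Cameron--Martin formula and the symmetry $\phi\mapsto-\phi$ bound the conditional expectation of $e^{\Phi(g_i)}$ from below by $e^{-\frac1{4\pi}\int|\nabla(\chi\eta)|^2}Z_i$. Now average over $\eta$.

For the Ising model, the first inequality is monotonicity in the boundary conditions. By \cite{DHN} and the Edwards--Sokal coupling, a circuit of plus spins surrounds the smaller disk within $B_i$ with probability at least $c$. Condition on the outermost such circuit. Monotonicity in the domain gives the second inequality. Combine the two and let the mesh tend to zero.
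\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_inf}]
Let $B=B(0,r)$ contain the insertions in its interior, and let $X_B\in\Hc$ be their amplitude in $B$. By gluing, the normalized correlation function is
\[
\la X\ra_\Lambda=(\xi_\Lambda,X_B),\qquad \xi_\Lambda:=\frac{\U_{\Lambda;B}^*\,\Omega}{Z(\mu\mathbf 1_\Lambda)} .
\]
We show that $\xi_\Lambda$ converges weakly.

Put $g=\mu\mathbf 1_{\Lambda\setminus B}$, and let $g^\vee(z)=(r/|z|)^{2y}g(r^2/\bar z)$ be its reflection. By (C1) and (C4), $\U^*_{\Lambda;B}\Omega$ is the amplitude of $B$ with coupling function $g^\vee$. Its squared norm is therefore $Z(g+g^\vee)$. Lemma \ref{lem_mix} and invariance under the reflection give
\[
Z(g+g^\vee)\le C\,Z(g\mathbf 1_{|z|>8r})^2\le C'\,Z(\mu\mathbf 1_\Lambda)^2 .
\]
So the vectors $\xi_\Lambda$ are bounded. They lie in the closed span of the vectors $|\prod_j\Phi(z_j)\ra$, and
\[
\Big(\xi_\Lambda,\Big|\prod_{j=1}^n\Phi(z_j)\Big\ra\Big)=r^{n\Delta}\,\frac{\la\prod_j\Phi(rz_j)\ra_g}{\la e^{\mu\Phi(\mathbf 1_B)}\ra_g}.
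\]
The numerator and the denominator are nondecreasing in $\Lambda$. For the boson this is Ginibre's inequality in the form of \cite{FP}, and for the Ising model it is the second Griffiths inequality. The denominator is bounded above and below by Lemma \ref{lem_mix}(1). The numerator is then bounded because $\xi_\Lambda$ is. Hence the ratio converges, and $\xi_\Lambda$ has a weak limit $\xi$.

The limiting correlation function is $(\xi,X_B)$, so it inherits smoothness and all identities from $X_B$. Since $(\xi,[\Omega]_B)=1$, Lemma \ref{lem_short} shows that $\oint\J_T\,[\nu]$ has a nonzero correlation with some $[A']$.
\end{proof}

\appendix
\section{Estimates for the unperturbed amplitudes}\label{app}

\begin{prop}\label{prop_onsager}
Both models satisfy Assumption \ref{assmp}. For the boson, the constants are locally uniform in $\beta$, and the operator $K$ in \eqref{eq_K} is norm continuous in $\beta$.
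\end{prop}
\begin{proof}
\textit{The boson.} Expanding the cosines, we may replace $\Phi(z_j)$ by $e^{\i q_j\phi(z_j)}$ with $q_j=\pm\beta$. Fix the left and right charges $p,\tilde p\in\R^k$ of the inputs. They determine the charges of the output. On this sector, $K$ is a phase times $K_p\otimes\overline{K_{\tilde p}}$, where $K_p$ is the chiral Heisenberg block. The operator norm and the Hilbert--Schmidt norm are both multiplicative under tensor products. So it suffices to study $K_p\otimes\overline{K_p}$ for real $p$.

This operator is a GFF expectation. Let $\phi$ be the whole-plane GFF modulo constants, with covariance $-\log|z-w|$. Put $f_0=\mathrm{id}$ and write $\phi\circ f_i|_\T=c_i+\varphi_i$, where $\varphi_i$ has mean zero. Let $\mathbb P_\T$ be the law of $\varphi_0$. Conditional expectation on the boundary values identifies $F_p\otimes\overline{F_p}$ isometrically with a dense subspace of $e^{\i pc}L^2(\mathbb P_\T)$. The matrix elements of $K_p\otimes\overline{K_p}$ are
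\[
\E\Big[e^{-\i p_0c_0}\,\overline{\psi_0(\varphi_0)}\prod_{i=1}^ke^{\i p_ic_i}\psi_i(\varphi_i)\prod_{j=1}^ne^{\i q_j\phi(z_j)}\Big],\qquad p_0=\sum_{i\ge1}p_i+\sum_jq_j .
\]
Here $e^{\i q\phi}=\lim\varepsilon^{-q^2/2}e^{\i q\phi_\varepsilon}$, with $\phi_\varepsilon$ the circle average.

Given the boundary values, the last product has expectation $\kappa\,e^{\i\sum q_j\eta(z_j)}$. Here $\eta$ is the harmonic extension to $\Sigma$, and $\kappa>0$ is the expectation for the Dirichlet GFF in $\Sigma$. To bound $\kappa$, condition outside the disjoint disks of radius $d_j/2$ around the $z_j$. Each factor is then replaced by a number of modulus $(d_j/2)^{-\Delta}$. This gives the Onsager inequality
\begin{equation}\label{eq_kappa}
\kappa\le\prod_j(d_j/2)^{-\Delta}.
\end{equation}
Given $\varphi=(\varphi_0,\dots,\varphi_k)$, the vector $(c_i-c_0)_{i\ge1}$ is Gaussian with a fixed nondegenerate covariance. Integrating it out, we find that the kernel of $K_p\otimes\overline{K_p}$ has modulus
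\begin{equation}\label{eq_kernel}
\kappa\,e^{-Q(p-p^*)}\,\varrho(\varphi).
\end{equation}
In this formula, $Q$ is a positive definite quadratic form depending only on the $f_i$. The vector $p^*$ is given by $p^*_i=-\sum_jq_j\omega_i(z_j)$, where $\omega_i$ is the harmonic measure of $f_i(\T)$. The function $\varrho$ is the density of $\varphi$ with respect to $\mathbb P_\T^{\otimes(k+1)}$.

We check that $\varrho$ exists and is square integrable. Let $\mathcal E_0(\varphi)$ be the sum of the actions of the harmonic extensions of the $\varphi_i$ to $\D$. Let $\mathcal E_\Sigma(\varphi)$ be the action of the harmonic extension to $\Sigma$, minimized over the $c_i$. The law of $\varphi$ is Gaussian with action $\mathcal E_0+\mathcal E_\Sigma$, and the reference measure has action $2\mathcal E_0$. The difference $\mathcal E_\Sigma-\mathcal E_0$ has a smooth kernel \cite[Section 4]{GKRV}. So $\varrho$ is proportional to $e^{-(\mathcal E_\Sigma-\mathcal E_0)}$. Weighting the reference measure by $\varrho^2$ gives the positive definite action $2\mathcal E_\Sigma$. Hence $\varrho\in L^2$.

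Summing over the sectors, we obtain
\[
\|K\|_{\mathrm{HS}}^2=\kappa^2\,\|\varrho\|_2^2\sum_{p,\tilde p}e^{-Q(p-p^*)-Q(\tilde p-p^*)} .
\]
The pairs $(p,\tilde p)$ run over a lattice in $\R^{2k}$. So the sum is bounded uniformly in $p^*$, and locally uniformly in $\beta$. With \eqref{eq_kappa}, this proves \eqref{eq_K}. The matrix elements of $K$ and the number $\|K\|_{\mathrm{HS}}$ are continuous in $\beta$. Therefore $K$ is continuous in Hilbert--Schmidt norm.

If $k=1$ and $f_1$ is affine, then $\varphi_0$ and $\varphi_1$ both have law $\mathbb P_\T$. So $\varrho$ is a doubly stochastic kernel, and \eqref{eq_kernel} gives $\|K_p\|^2\le\kappa$. Distinct sectors are mapped to distinct sectors. Hence $\|K\|\le\kappa$, uniformly in $f_1$.

\textit{The Ising model.} Write $\F=\F^+\oplus\F^-$, where $\F^-$ is the summand with $h=1/16$. We use bosonization, see \cite[Chapter 12]{DMS}, and \cite{DGH} for the chiral algebras. It states that the subtheory $(\F^+\otimes\F^+)\oplus(\F^-\otimes\F^-)$ of two copies of the Ising CFT is unitarily isomorphic to the $\Cb$-even part of the boson with $\beta^2=1/2$. The isomorphism sends $\sigma\otimes\sigma$ to $\sqrt2\cos\beta\phi$.

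Restrict each input of $K$ to $\F^+$ or $\F^-$. The output then has a definite parity as well. So $K\otimes K$ is $2^{n/2}$ times a restriction of the boson operator, whose field has dimension $1/4$. Therefore
\[
\|K\|^2=\|K\otimes K\|\le C^{n+1}\prod_jd_j^{-1/4},
\]
with the same uniformity as for the boson. Summing over the $2^k$ choices of parities finishes the proof.
\end{proof}

\end{document}
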